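# Acceleration is optimal for low-memory least squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that learning a linear function to accuracy $\epsilon$ from a stream of noiseless Gaussian samples, in dimension $d$ and with condition number $\kappa$, requires either $d^2/\mathrm{poly}(\kappa/\epsilon)$ bits of memory or $\Omega(d\sqrt\kappa\log(1/\epsilon))$ samples. The algorithm is otherwise unrestricted. Accelerated stochastic gradient descent attains this sample bound, while $d$ samples suffice without a memory limit. This proves a conjecture of Sharan, Sidford and Valiant, with memory threshold $d^2/\mathrm{poly}(\kappa)$ in place of $\Omega(d^2)$. It also shows that the bias term in the rates of stochastic least-squares algorithms is unavoidable under limited memory.

## 1. Introduction

Risk bounds for streaming least squares have two terms. The variance term $\sigma^2d/n$ is statistically necessary. The bias term measures how fast the initial condition is forgotten, and ordinary least squares does not pay it. Flammarion and Bach [1] obtained a bias term of order $1/n$ for composite problems and asked about order $1/n^2$. We determine how small this term can be for any algorithm with limited memory.

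**Model.** An *$S$-bit algorithm* reads i.i.d. samples once and keeps one of at most $2^S$ states between samples. Its transitions and output are arbitrary measurable functions. They may depend on time and on a free random tape, and they see the current sample with infinite precision.

### Previous results

Let $x\sim N(0,\Sigma)$ with $\Sigma\preceq I$, and let the label noise have variance $\sigma^2$. Following Jain et al. [2], Varre and Flammarion [3, Corollary 2] gave an accelerated method that stores $O(d)$ real numbers and has expected excess risk

$$O\big(d^2\|\theta_{\rm init}-\theta_*\|^2/n^2+\sigma^2d/n\big).\tag{1}$$

If $\sigma=0$ and $\Sigma\succeq I/\kappa$, restarting it gives accuracy $\epsilon$ after $O(d\sqrt\kappa\log(1/\epsilon))$ samples. The lower bound in [3] covers gradient-span methods at $n=\lfloor d/2\rfloor$. That paper leaves Gaussian features and memory lower bounds open.

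Sharan, Sidford and Valiant [4] proved an $\Omega(d\log\log(1/\epsilon))$ sample bound for isotropic Gaussians, small $\epsilon$ and subquadratic memory. This was recently improved to $\Omega(d\log(1/\epsilon))$ [5]. For ill-conditioned Gaussians with exact labels, [4, §1.1] conjectures that constant accuracy requires either $\Omega(d^2)$ bits or $d\cdot\mathrm{poly}(\kappa)$ samples. To my knowledge, no lower bound growing with $\kappa$ was known in this setting.

Other memory lower bounds concern adversarial streams [6], nonsmooth convex functions [7, 8], or particular spectral and source regimes [9]. Matrix–vector query bounds [10, 11] do not apply to an algorithm that sees the samples. For clustered spectra, linear memory can avoid polynomial dependence on the global condition number [12].

### New results

**Theorem 1.** There is an absolute constant $C_0$ with the following property. Let $\kappa\ge16$, $0<\epsilon\le10^{-6}$ and $1\le S\le(\epsilon/\kappa)^{C_0}d^2$. There is a distribution over pairs $(\Sigma,\theta_*)$, with $I/\kappa\preceq\Sigma\preceq I$ and $\|\theta_*\|=1$, such that every $S$-bit algorithm given

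$$n\le10^{-3}\,d\sqrt\kappa\,\ln(1/\epsilon)$$

samples $x_i\sim N(0,\Sigma)$, $y_i=\langle x_i,\theta_*\rangle$, satisfies $\Pr[\|\hat\theta-\theta_*\|\le\epsilon]\le\epsilon$.

This matches the sample complexity of restarted acceleration up to a constant factor. Throughout, $c$ and $C$ denote positive absolute constants.

**Corollary 2.** If $\kappa\ge16$ and $1\le S\le d^2/C$, reaching accuracy $10^{-6}$ with probability $1/2$ requires $n\ge c\,d\min\{\kappa,(d^2/S)^c\}^{1/2}$. In particular, for fixed $a>0$ and $\kappa\le\mathrm{poly}(d)$, memory $d^{2-a}$ forces $d\,\kappa^{\Omega(a)}$ samples.

*Proof.* Apply Theorem 1 with $\epsilon=10^{-6}$ and condition number $\min\{\kappa,\epsilon(d^2/S)^{1/C_0}\}$. ∎

**Corollary 3.** Let $n\ge d$, $0\le\sigma\le1$ and $1\le S\le c(d/n)^Cd^2$. Over Gaussian problems with $\Sigma\preceq I$ and $\|\theta_*\|\le1$, every $S$-bit algorithm has worst-case expected excess risk at least $c(d^2/n^2+\sigma^2d/n)$.

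*Proof.* The second term is the classical minimax bound. For the first, take $\epsilon=10^{-6}$ and $\kappa=C(n/d)^2$. The excess risk is at least $\|\hat\theta-\theta_*\|^2/(2\kappa)$, and an algorithm can add label noise itself. ∎

So both terms of (1) are optimal. The lower bound also applies to every class of composite problems that contains the unregularized or the unit-ball-constrained case.

The exponent $C_0$ is large and not optimized. I do not obtain a memory threshold $cd^2$ with $c$ independent of $\kappa$, and that form of the conjecture remains open.

### Outline

The hard parameter is a power series in a random unitary matrix $U$. Section 3 proves a communication lower bound for multiplying a vector by a sequence of unitary matrices. Section 4 embeds that problem in $U$ and shows that, with noisy data, each $\Theta(d)$ samples reveal only $O(1)$ further powers. Sections 5 and 6 remove the noise by hiding it in extra covariates.

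## 2. The hard instance

We identify $\mathbb C^p$ with $\mathbb R^{2p}$. Inner products and standard Gaussians refer to the real coordinates. For matrices, $\|\cdot\|$ is the operator norm. We use the following standard *cap bound*: a ball of radius $\rho\le1$ contains at most a fraction $\rho^{k-1}$ of the unit sphere of $\mathbb R^k$.

Let $N=C_1\kappa/\epsilon$, where $C_1$ is a sufficiently large absolute constant. The constants $C$ in the proof do not depend on $C_1$. It suffices to treat $1\le S\le d^2N^{-2000}$, so $d\ge N^{1000}$. Put

$$p=2\lfloor d/8\rfloor,\quad\beta=1-\frac2{\sqrt\kappa},\quad T=\Big\lfloor\frac{\sqrt\kappa\ln(1/\epsilon)}{16}\Big\rfloor,\quad K=\lceil\sqrt\kappa\ln(\kappa/\epsilon)\rceil,$$

$$m=\lfloor pN^{-20}\rfloor,\quad B=\lfloor pN^{-22}\rfloor,\quad r=\lfloor pN^{-70}\rfloor,\quad s=N^{-400},\quad\tau=N^{-420}.$$

Then $6\le2T\le K\le N$, $\beta^{4T}\ge\epsilon$ and $\beta^K\le(\epsilon/\kappa)^2$. We use $4p$ coordinates. Any remaining ones are independent standard Gaussians with coefficient zero.

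Draw independently a Haar matrix $U\in\mathrm U(p)$, a uniform unit vector $v\in\mathbb C^p$, and uniform unit vectors $\omega,w\in\mathbb R^p$. Define

$$\theta_0=\sqrt{1-\beta^2}\,(U^*-\beta I)^{-1}v=\sum_{j\ge1}a_jU^jv,\qquad a_j=\sqrt{1-\beta^2}\,\beta^{j-1}.$$

With $\alpha=\sqrt{1-s^2-\tau^2}$, set

$$\vartheta=\theta_0/\|\theta_0\|,\qquad\theta=(\alpha\vartheta,\tau\omega),\qquad\theta_*=(\theta,sw).$$

For independent standard Gaussians $g,z\in\mathbb C^p$ and $x^{(2)},x'\in\mathbb R^p$, a sample is

$$x^{(1)}=\tfrac12(Ug+\tau z-\beta g),\quad\bar x=(x^{(1)},x^{(2)}),\quad x=(\bar x,x'),\quad y=\langle\bar x,\theta\rangle+s\langle x',w\rangle.$$

Thus $\|\theta_*\|=1$ and $y=\langle x,\theta_*\rangle$. The singular values of $(U-\beta I)/2$ lie in $[\kappa^{-1/2},1-\kappa^{-1/2}]$, so $I/\kappa\preceq\Sigma\preceq I$.

We have $\|\theta_0\|^2=\sum_{j\in\mathbb Z}\beta^{|j|}v^*U^jv$. For $j\ne0$, the identity $\mathbb E|\operatorname{tr}U^j|^2=\min(|j|,p)$ [13] gives

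$$\mathbb E|v^*U^jv|^2=\frac{\mathbb E|\operatorname{tr}U^j|^2+p}{p(p+1)}\le\frac2p.$$

By Minkowski's inequality,

$$\mathbb E\|\vartheta-\theta_0\|^2\le\mathbb E(\|\theta_0\|^2-1)^2\le2\kappa/p\le\tau^2.\tag{2}$$

## 3. Pointer chasing on the unitary group

Let $h=(h_1,\dots,h_T)$ consist of independent Haar elements of $\mathrm U(m)$, where $m\ge2$. Put $q_t=h_t\cdots h_1$ and $q_0=I$, and let $e$ be the first basis vector. Let $\Delta_j$ be the Laplacian in $h_j$ for the Frobenius metric.

Players speak in the order $1,\dots,T$. Player $t$ sends a message $\pi_t$ from a finite alphabet with probability $\phi_t(\pi_t\mid\pi_{<t},h)$, which **does not depend on $h_t$**. This is a version of number-on-the-forehead pointer jumping [14].

**Theorem 4.** Suppose every $\phi_t$ is smooth and positive, and $\Delta_j\ln\phi_t\ge-L$ everywhere for all $j,t$. Let $A(\pi,h_{<T})$ be a measurable family of subsets of the unit sphere of $\mathbb C^m$, each of uniform measure at most $\delta$. Then

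$$\Pr[q_Te\in A(\pi,h_{<T})]\le\delta\,4^T\exp\big(36\sqrt{T^3L/m}\big).$$

We use the following classical facts [15].

- Irreducible representations $V_\lambda$ of $\mathrm U(m)$ are indexed by integer sequences $\lambda_1\ge\dots\ge\lambda_m$.
- The Laplacian acts on $V_\lambda$ as $-c(\lambda)$, where $c(\lambda)=\sum_i\lambda_i^2+\sum_{i<j}(\lambda_i-\lambda_j)$.
- Under the stabilizer $H=\mathrm U(m-1)$ of $e$, the space $V_\lambda$ splits into exactly one copy of each $V_\mu$ with $\lambda_i\ge\mu_i\ge\lambda_{i+1}$.

Call such a pair $\gamma=(\lambda,\mu)$ a *label*, and put $\varrho(\gamma)=\dim V_\lambda/\dim V_\mu$.

*Proof.* **Step 1: the representations.** The matrices $q_1,\dots,q_T$ are independent and Haar. On square-integrable functions of $h$ and a partial transcript, define unitary representations

$$(\mathcal R_t(a)f)(q_1,\dots,q_T)=f(q_1,\dots,q_{t-1},q_ta,\dots,q_Ta).$$

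This action changes only $h_t$, replacing it by $h_tq_{t-1}aq_{t-1}^{-1}$. Conjugation preserves the metric, so the Laplacian of $\mathcal R_t$ is $\Delta_t$. Let $P^t_\gamma$ project onto the vectors of type $\lambda$ under $\mathcal R_t$ and type $\mu$ under its restriction to $H$.

**Step 2: a dimension count.** Let $X$ be an orthogonal projection commuting with $\mathcal R_t(H)$, and put $\bar X=\int\mathcal R_t(a)X\mathcal R_t(a)^*\,da$. We claim that

$$\|XP^t_\gamma\|^2\le\varrho(\gamma)\|\bar X\|.\tag{3}$$

Write the $\lambda$-isotypic space as $V_\lambda\otimes M$. By Schur's lemma and multiplicity one, the compression of $X$ to it is $\bigoplus_\mu I_{V_\mu}\otimes X_\mu$, with $X_\mu\succeq0$. The compression of $\bar X$ is then $I_{V_\lambda}\otimes\sum_\mu X_\mu/\varrho(\lambda,\mu)$. Since $\|XP^t_\gamma\|^2=\|X_\mu\|$, (3) follows.

Now $\mathcal R_t(a)$ is the product of $\mathcal R_{t+1}(a)$ and the translation of $q_t$ alone. That translation commutes with all of $\mathcal R_{t+1}$. Hence $P^{t+1}_{\gamma'}$ commutes with $\mathcal R_t(H)$, and its averages under $\mathcal R_t$ and $\mathcal R_{t+1}$ coincide. The latter has norm at most $1/\varrho(\gamma')$. So

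$$\|P^{t+1}_{\gamma'}P^t_\gamma\|^2\le\varrho(\gamma)/\varrho(\gamma').\tag{4}$$

From now on, let $X$ be multiplication by the indicator of $q_Te\in A(\pi,h_{<T})$. It commutes with $\mathcal R_T(H)$ and has $\|\bar X\|\le\delta$. So

$$\|XP^T_\gamma\|^2\le\delta\varrho(\gamma).\tag{5}$$

**Step 3: counting labels.** Suppose $c(\lambda)\le mx$, and let $k$ be a median entry of $\lambda$. The two parts of $c(\lambda)$ are at least $mk^2/2$ and $\frac m2\sum_i|\lambda_i-k|$. Hence $|k|\le\sqrt{2x}$, and the positive and negative parts of $\lambda-k$ are partitions of size at most $2x$. By interlacing, the same holds for $\mu-k$.

The number of partitions of size at most $y$ is at most

$$\inf_{a>0}e^{ay}\prod_{i\ge1}(1-e^{-ai})^{-1}\le\inf_{a>0}e^{ay+\pi^2/(6a)}=e^{\pi\sqrt{2y/3}}.$$

So at most $(1+2\sqrt{2x})e^{4\pi\sqrt{4x/3}}\le e^{18\sqrt x}$ labels have $c(\lambda)\le mx$. For $u>0$ this gives

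$$\mathcal Z(u):=\sum_\gamma e^{-uc(\lambda)}\le\int_0^\infty e^{-x+18\sqrt{x/(um)}}\,dx\le2e^{162/(um)}.$$

**Step 4: inserting the heat flow.** As in Hellinger-distance arguments [16], we use square roots of transcript probabilities. Put $\psi_t=\prod_{i\le t}\sqrt{\phi_i}$, so the probability to be bounded is $\|X\psi_T\|^2$.

Let $\mathcal V_t$ append $\pi_t$ to the transcript and multiply by $\sqrt{\phi_t}$. It is a positivity-preserving isometry. It intertwines $\mathcal R_t$, because $\phi_t$ does not depend on $h_t$.

We have $\Delta_j\psi_t\ge\psi_t\Delta_j\ln\psi_t\ge-\frac{TL}2\psi_t$. The heat semigroup preserves positivity, so $e^{u\Delta_j}\psi_t\ge e^{-uTL/2}\psi_t$. By induction, pointwise,

$$\psi_T\le e^{uT^2L/2}\,\mathcal V_Te^{u\Delta_T}\cdots\mathcal V_1e^{u\Delta_1}1.$$

Multiply by $X$ and expand $e^{u\Delta_t}=\sum_\gamma e^{-uc(\lambda)}P^t_\gamma$. Apart from its scalar weight, each term is

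$$(XP^T_{\gamma_T})\,\mathcal V_T\,(P^T_{\gamma_T}P^{T-1}_{\gamma_{T-1}})\,\mathcal V_{T-1}\cdots(P^2_{\gamma_2}P^1_{\gamma_1})\,\mathcal V_1P^1_{\gamma_1}1.$$

It vanishes unless $\gamma_1$ is trivial. In that case (4) and (5) telescope, and its norm is at most $\sqrt\delta$. Therefore

$$\|X\psi_T\|^2\le\delta\,e^{uT^2L}\mathcal Z(u)^{2T}\le\delta\,4^Te^{uT^2L+324T/(um)}.$$

Optimize over $u$. ∎

## 4. High powers cannot be learned from noisy products

Consider the following *noisy game*. Let $G_t,Z_t\in\mathbb C^{p\times p/2}$, $t\le T$, be independent standard Gaussian matrices. The player knows $v$ and all the $G_t$, and may use independent randomness. In round $t$ it sees $UG_t+\tau Z_t$ and all earlier messages. If $t<T$, it writes a message of $S_1=\lfloor p^2N^{-1800}\rfloor$ bits. In round $T$ it outputs $\hat\vartheta$.

**Proposition 5.** Every strategy satisfies $\Pr[\|\hat\vartheta-\vartheta\|\le2\epsilon]\le e^{-2m}$.

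*Proof.* Condition on the $G_t$. Let $E_t$ be the complex column span of $G_t$, and put $E_t=E_T$ for $t>T$. We follow $U^jv$ and repeatedly split it into a part inside $E_{t+1}$ and a part orthogonal to it. The second part can be rotated without round $t+1$ noticing.

**Step 1: a construction of $(U,v)$.** A *frame* is a $p\times m$ matrix with orthonormal columns. Put $k=mK(K+1)$ and $b_{j,t}=2^{-j}\binom jt$.

Draw a uniform frame $F_{0,0}$ and set $v=F_{0,0}e$. Independently draw a uniform system of mutually orthogonal frames $J^i_{j,t}$, for $i\in\{0,1\}$ and $0\le t\le j<K$. Define

$$\sqrt{2b_{j+1,t}}\,F_{j+1,t}=\sqrt{b_{j,t}}\,J^0_{j,t}+\sqrt{b_{j,t-1}}\,J^1_{j,t-1},\tag{6}$$

omitting out-of-range terms. Each $J$ occurs once. By Pascal's rule and unitary invariance, the $F_{j,t}$ with $j\ge1$ form a uniform system of mutually orthogonal frames, independent of $F_{0,0}$.

Visit the nodes $(j,t)$ with $j<K$ in lexicographic order, creating two frames $D^0_{j,t},D^1_{j,t}$ at each. Let $\mathcal D$ be the span of the $D$'s at earlier nodes. Let $P^0$ and $P^1$ project onto $E_{t+1}\cap\mathcal D^\perp$ and $E_{t+1}^\perp\cap\mathcal D^\perp$. Set

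$$D^i_{j,t}=\operatorname{pol}(P^iF_{j,t}),\qquad\operatorname{pol}(M)=M(M^*M)^{-1/2}.$$

Given the earlier $F$'s, each $P^i$ is fixed and has rank between $p/2-k$ and $p/2$. Also $F_{j,t}$ is a uniform frame in a subspace of codimension at most $k$. So the $D$'s are almost surely well defined, and they are mutually orthogonal.

Finally, draw $U$ uniformly among unitary matrices with $UD^i_{j,t}=J^i_{j,t}$ for all indices. Each $D$ depends only on $F_{0,0}$ and earlier $J$'s. This is therefore the law obtained by querying a Haar matrix adaptively on orthogonal frames. Thus $U$ is Haar and independent of $v$ and the $G_t$, as required.

**Step 2: approximating the powers.** Fix a node, write $F=F_{j,t}$, and condition on the earlier $F$'s. For a unit vector $a$, the mean of $\|P^iFa\|^2$ is $1/2+O(k/p)$. Concentration on the sphere and a $1/4$-net of size $9^{2m}$ give

$$\|2F^*P^iF-I\|\le C\sqrt{k/p}$$

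except with probability $e^{-k}$. Let $\mathcal G$ be the event that this holds at every node for both $i$. Its complement has probability at most $ke^{-k}\le e^{-3m}$.

On $\mathcal G$, both $\|D^i-\sqrt2P^iF\|$ and $\|(I-P^0-P^1)F\|^2$ are at most $C\sqrt{k/p}$. Hence $\|F-(D^0+D^1)/\sqrt2\|\le C(k/p)^{1/4}$. Put $Y_j=\sum_t\sqrt{b_{j,t}}F_{j,t}$. By (6),

$$Y_{j+1}=U\sum_t\sqrt{b_{j,t}}\,(D^0_{j,t}+D^1_{j,t})/\sqrt2.$$

So $\|Y_je-U^jv\|\le CK^2(k/p)^{1/4}$ for $j\le K$. Let $\tilde\theta=\sum_{j=1}^Ka_jY_je$. On $\mathcal G$,

$$\|\tilde\theta-\theta_0\|\le CK^3(k/p)^{1/4}+\frac{\beta^K}{1-\beta}\le CN^{-3/2}+\frac\epsilon2\le\epsilon.$$

Since $\|\tilde\theta\|^2=1-\beta^{2K}$, we obtain

$$\|\tilde\theta-\vartheta\|\le3\epsilon\quad\text{on }\mathcal G.\tag{7}$$

**Step 3: planting the pointer.** Draw independent Haar $h_1,\dots,h_T\in\mathrm U(m)$. Put $h_t=I$ for $t>T$, and $q_t=h_t\cdots h_1$. Replace each $J^i_{j,t}$ by $J^i_{j,t}q_{t+i}$. This preserves the law of the system $J$.

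By (6), $F_{j,t}$ becomes $F_{j,t}q_t$. By induction, all the spans $\mathcal D$ are unchanged and $D^i_{j,t}$ becomes $D^i_{j,t}q_t$. Keeping $U$ unchanged on the orthogonal complement of the $D$'s, we get

$$U_h=U+\sum_{j,t}J^1_{j,t}(h_{t+1}-I)(D^1_{j,t})^*.\tag{8}$$

The transformed construction has the same law as the original, so we may play the game with $U_h$. Since $D^1_{j,t-1}$ is orthogonal to $E_t$, **the matrix $U_hG_t$ does not depend on $h_t$.**

Using the untransformed frames, define

$$a_*^2=\sum_{T\le t\le j\le K}a_j^2b_{j,t},\qquad\Phi=a_*^{-1}\sum_{T\le t\le j\le K}a_j\sqrt{b_{j,t}}\,F_{j,t}.$$

Then $\Phi$ is a frame, and the transformed $\tilde\theta$ satisfies $\Phi^*\tilde\theta=a_*q_Te$. For $j\ge2T$ we have $\sum_{t\ge T}b_{j,t}\ge1/2$. Hence $a_*^2\ge(\beta^{4T-2}-\beta^{2K})/2\ge\epsilon/4$. By (7), success on the transformed event $\mathcal G$ implies

$$\|q_Te-\Phi^*\hat\vartheta/a_*\|\le10\sqrt\epsilon\le10^{-2}.$$

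By the cap bound, this places $q_Te$ in a set of measure at most $e^{-6m}$.

**Step 4: short messages are smooth.** This step is a pointwise relative of the bounds on Fisher information by message length in [17]. Except with probability $Te^{-p}$, all $\|G_t\|\le C\sqrt p$. Assume this, and condition on everything except $h$ and $Z_1,\dots,Z_{T-1}$. Mix each message distribution equally with the uniform one. This lowers the success probability by a factor of at most $2^T$.

Each message probability now has the form

$$\phi=\mathbb Ef(U_hG_t/\tau+Z),\qquad2^{-S_1-1}\le f\le1,$$

with $Z$ standard Gaussian. By (8), $U_hG_t/\tau$ is affine in $h_j$. Its linear part $\mathcal M$ has norm at most $a:=C\sqrt{Kp}/\tau$ between Frobenius norms.

Let $\nu$ be the law of $Z$ tilted by $f/\phi$. As a function of the Gaussian mean, $\ln\phi$ has gradient $\mathbb E_\nu Z$ and Hessian $\operatorname{Cov}_\nu Z-I$. Let $X_1,\dots,X_{m^2}$ be an orthonormal basis of the skew-Hermitian matrices, so that $\sum_iX_i^2=-mI$. With $\zeta_i=\mathcal M(h_jX_i)$,

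$$\Delta_j\ln\phi=\sum_i\big(\operatorname{Var}_\nu\langle Z,\zeta_i\rangle-\|\zeta_i\|_F^2\big)-m\langle\mathbb E_\nu Z,\mathcal Mh_j\rangle.$$

Talagrand's inequality [18] states that $W_2^2(\nu,N(0,I))\le2\,\mathrm{KL}(\nu\|N(0,I))$. Here the right side is at most $4S_1$. Therefore $\|\mathbb E_\nu Z\|_F\le2\sqrt{S_1}$ and

$$\Big(\sum_i\operatorname{Var}_\nu\langle Z,\zeta_i\rangle\Big)^{1/2}\ge\Big(\sum_i\|\zeta_i\|_F^2\Big)^{1/2}-2a\sqrt{S_1}.$$

We also have $\sum_i\|\zeta_i\|_F^2\le a^2m^2$ and $\|\mathcal Mh_j\|_F\le a\sqrt m\le a^2$. Hence $\Delta_j\ln\phi\ge-L$ with $L=6a^2m\sqrt{S_1}$. Our parameters give $36\sqrt{T^3L/m}\le CpN^{-28}\le m$.

The output depends only on the messages and $h_{<T}$. Apply Theorem 4 with an empty last message. The success probability is at most

$$e^{-3m}+Te^{-p}+8^Te^me^{-6m}\le e^{-2m}.\qquad∎$$

## 5. Three information inequalities

To an algorithm that does not know $w$, the term $s\langle x',w\rangle$ looks like noise. Lemma 6 shows that this noise cannot be estimated while $\theta$ is uncertain. Lemma 7 shows that a short message then reveals little about $w$, even to someone who knows $\theta$. Lemma 8 shows that the noise then remains nearly independent of $x'$.

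We use the Donsker–Varadhan inequality $\mathbb E_Pf\le\mathrm{KL}(P\|Q)+\ln\mathbb E_Qe^f$. For an event $\mathcal A$, write $\mathbb E_{\mathcal A}[\,\cdot\,]=\mathbb E[1_{\mathcal A}\,\cdot\,]$. If $\mathcal A$ is determined by the conditioning, $I_{\mathcal A}$ denotes conditional mutual information integrated over $\mathcal A$ only.

**Lemma 6.** Let $\theta$ be a random vector and $\mathcal S$ side information that determines an event $\mathcal A$ and a matrix $X^0$ with $B$ rows. Let $Z$ and $\xi\in\mathbb R^B$ be standard Gaussian, independent of each other and of $(\theta,\mathcal S)$. For $0<\ell\le1$, put $Y=(X^0+\ell Z)\theta$. Let $\theta'$ be a conditionally independent copy of $\theta$ given $\mathcal S$.

Suppose that $\mathbb EY_i^2\le1$ for all $i$, that $\mathbb E\prod_i(1+Y_i^2)\le2^B$, and that

$$\mathbb E_{\mathcal A}\big[(\ell\|\theta-\theta'\|)^{-B-2}\,1\{\|\theta-\theta'\|<\epsilon\}\big]\le(2\pi)^{-B}.\tag{9}$$

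Then $I_{\mathcal A}(\xi;Y+s\xi\mid\mathcal S,Z)\le CBs^{1/8}(\ell\epsilon)^{-1/2}$.

*Proof.* Since the $\xi_i$ are independent, the chain rule bounds the left side by

$$\sum_iI_{\mathcal A}(\xi_i;Y_i+s\xi_i\mid\mathcal S,Z,Y_{-i}).$$

Fix $i$ and work on $\mathcal A$. Put $F(\theta,\theta')=(\ell\|\theta-\theta'\|)^{-3}1\{\|\theta-\theta'\|<\epsilon\}$. We use the slicing argument of Marstrand and Mattila [19, Ch. 9–10].

Let $\mu$ be the law of $\theta$ given $\mathcal S$. For fixed $\theta,\theta'$, the Gaussian vector $Y_{-i}(\theta)-Y_{-i}(\theta')$ has density at most $(\ell\|\theta-\theta'\|)^{-(B-1)}$. Let $\mu_{y,\eta}$ be the restriction of $\mu$ to $\{\|Y_{-i}(\theta)-y\|\le\eta\}$, divided by the volume of an $\eta$-ball. By Fubini, for any $F_0\ge0$,

$$\mathbb E_{Z_{-i}}\int\!\!\iint F_0\,d\mu_{y,\eta}\,d\mu_{y,\eta}\,dy\le\iint F_0\,(\ell\|\theta-\theta'\|)^{-(B-1)}\,d\mu\,d\mu.\tag{10}$$

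Taking $F_0=1$ and $\eta\to0$ shows that $Y_{-i}$ almost surely has an $L^2$ density $f$ given $(\mathcal S,Z_{-i})$. For almost every $y$, the measures $\mu_{y,\eta}$ converge weakly to $f(y)\mu_y$, where $\mu_y$ is the conditional law given $Y_{-i}=y$. Let $\mathcal E=\iint F\,d\mu_y\,d\mu_y$, evaluated at $y=Y_{-i}$. Since $F$ is lower semicontinuous, (9), (10) and Fatou's lemma give

$$\mathbb E_{\mathcal A}[f(Y_{-i})\,\mathcal E]\le(2\pi)^{-B}.$$

Let $\nu$ be the standard Cauchy density and $V=\prod_{j\ne i}\nu(Y_j)$. Then $\mathbb E_{\mathcal A}[V/f(Y_{-i})]\le1$ and $\mathbb E[1/V]\le(2\pi)^B$. By Cauchy–Schwarz, $\mathbb E_{\mathcal A}f(Y_{-i})^{-1/2}\le(2\pi)^{B/2}$. Hölder's inequality now gives $\mathbb E_{\mathcal A}\mathcal E^{1/3}\le1$.

Consider the law of $Y_i$ given $(\mathcal S,Z,Y_{-i})$. Averaged over row $i$ of $Z$, the squared modulus of its characteristic function at frequency $k$ is at most $\iint e^{-k^2\ell^2\|\theta-\theta'\|^2/2}\,d\mu_y\,d\mu_y$. By Plancherel, this law has a density $g$ with $\mathbb E_{Z_i}\|g'\|_2^2\le(\ell\epsilon)^{-3}+\mathcal E$. Hence

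$$\mathbb E_{\mathcal A}\|g'\|_2^{2/3}\le2/(\ell\epsilon).$$

Put $y_i=Y_i+s\xi_i$. For $0<\eta\le1/2$, the $i$th information term is at most

$$\mathbb E_{\mathcal A}\ln\frac{g(Y_i)}{(1-\eta)g(y_i)+\eta\nu(y_i)}.$$

Use $g(Y_i)\le g(y_i)+\sqrt{s|\xi_i|}\,\|g'\|_2$ and $\ln(1+x)\le3x^{1/3}$. The term is then at most

$$2\eta+3\,\mathbb E_{\mathcal A}\Big(\frac{\sqrt{s|\xi_i|}\,\|g'\|_2}{\eta\,\nu(y_i)}\Big)^{1/3}\le2\eta+Cs^{1/6}\eta^{-1/3}(\ell\epsilon)^{-1/2},$$

by Cauchy–Schwarz and $\mathbb Ey_i^2\le2$. Take $\eta=s^{1/8}/2$. ∎

For a random unit vector $w$, or a tuple of them, let $\mathsf D(w\mid\cdot)$ be the expected divergence of its conditional law from the uniform product law. Further conditioning increases $\mathsf D$ by the corresponding conditional mutual information.

**Lemma 7.** Let $\Theta$ and a unit vector $w\in\mathbb R^p$ have any joint law, and let $\xi\in\mathbb R^B$ be a function of $\Theta$. Given these, let $X'$ be a standard Gaussian $B\times p$ matrix conditioned on $X'w=\xi$. Let $M$ be a function of $X'$ with at most $2^S$ values. Put $A=\mathsf D(w\mid\Theta)+\mathrm{KL}(\xi\|N(0,I))$. Then

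$$\mathsf D(w\mid\Theta,M)\le(1+2r/p)A+S/r+Cr\ln(ep/r).$$

*Proof.* Assume $A<\infty$, and regard $\xi$ as a component of $\Theta$. Under $\mathsf P$, draw $X'$ and then $r$ conditionally independent copies $(\Theta_a,w_a)$. Write $W=[w_1\cdots w_r]$, $\Xi=X'W$ and $\Gamma=W^\top W$. Divergence from a product law is superadditive, so

$$r\,\mathsf D(w\mid\Theta,M)\le\mathsf D(W\mid\Theta_{1:r},M)\le\mathsf D(W\mid\Theta_{1:r})+S.\tag{11}$$

Under $\mathsf Q$, let $X'$ be standard Gaussian and the $w_a$ independent and uniform. Set $\xi_a=X'w_a$, and draw $\Theta_a$ from the original conditional law of $\Theta$ given $\xi=\xi_a$. For one copy, $w$ and $\xi$ are independent under $\mathsf Q$, so the divergence of $\mathsf P$ from $\mathsf Q$ is exactly $A$. For $r$ copies, the chain rule starting from $X'$ gives $\mathrm{KL}(\mathsf P\|\mathsf Q)\le rA$.

Under $\mathsf Q$ and given $W$, the rows of $\Xi$ are independent $N(0,\Gamma)$. Call this density $\varphi_\Gamma$. Let $\bar\varphi$ be the average of $\varphi_{LL^\top}$ over $L$ in the Frobenius ball of radius $3\sqrt r$ in $\mathbb R^{r\times r}$. Replacing $\varphi_\Gamma$ by $\bar\varphi$ gives a reference law in which $W$ is uniform and independent of $\Theta_{1:r}$. Therefore

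$$\mathsf D(W\mid\Theta_{1:r})\le rA+\mathbb E_{\mathsf P}\ln\frac{\varphi_\Gamma(\Xi)}{\bar\varphi(\Xi)}.\tag{12}$$

Put $\eta=r/p$ and consider $L=\Gamma^{1/2}((1+\eta)I+\eta E)$ with $\|E\|\le1$. These matrices lie in the ball and satisfy $\Gamma\preceq LL^\top\preceq(1+2\eta)^2\Gamma$. So $\varphi_{LL^\top}\ge(1+2\eta)^{-rB}\varphi_\Gamma\ge e^{-2r^2}\varphi_\Gamma$.

A uniform point of the Frobenius ball has operator norm at most $C$ with probability at least $1/2$. Hence these $L$ fill at least a fraction $(\det\Gamma)^{r/2}(\eta/C)^{r^2}$ of the ball, and

$$\ln(\varphi_\Gamma/\bar\varphi)\le Cr^2\ln(ep/r)+\tfrac r2\ln(1/\det\Gamma).\tag{13}$$

Under $\mathsf Q$, $\det\Gamma$ is a product of independent $\mathrm{Beta}(\frac{p-j}2,\frac j2)$ variables, $1\le j<r$. Since $r\le p/4$, each has moment of order $-p/4$ at most $C^p$. Donsker–Varadhan gives $\mathbb E_{\mathsf P}\ln(1/\det\Gamma)\le4rA/p+Cr$. Combine this with (11)–(13). ∎

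**Lemma 8.** If a standard Gaussian $B\times p$ matrix $X'$ is independent of a random unit vector $w$, then $I(X';X'w)\le\mathsf D(w)+CB^2/p$.

*Proof.* Put $\xi=X'w$ and $V=X'X'^\top$. Both $X'$ and $\xi$ are marginally standard Gaussian. For uniform $w$, their joint density relative to the product of the marginals is

$$f=\frac{2^{B/2}\,\Gamma(p/2)}{\Gamma((p-B)/2)}(\det V)^{-1/2}(1-\xi^\top V^{-1}\xi)_+^{(p-B-2)/2}e^{\|\xi\|^2/2},$$

where $\Gamma(\cdot)$ is the gamma function. For general $w$, data processing gives $I(X';\xi)\le\mathsf D(w)+\mathbb E\ln f$.

The prefactor of $f$ is at most $p^{B/2}$. The determinant is a product of $\chi^2_{p-j}$ variables, $0\le j<B$, so $\mathbb E\ln\det V\ge B\ln(p-B-1)$. Finally, $\xi^\top V^{-1}\xi$ is the squared projection of $w$ on a uniform $B$-dimensional subspace, so its mean is $B/p$. Therefore

$$\mathbb E\ln f\le\frac B2\ln\frac p{p-B-1}+\frac{B(B+2)}{2p}\le\frac{CB^2}p.\qquad∎$$

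## 6. Proof of Theorem 1

The instance distribution is fixed, so we may assume that the algorithm is deterministic. The bound on $n$ implies $n\le(T-2)p/2$. Pad the stream with ignored samples and cut it into $R$ batches of size $B$. Then $RB\le(T-1)p/2\le Np$ and $R\le N^{23}$. Let $\pi_t$ be the state after batch $t$, and put $\Theta=(U,v,\omega)$.

**Step 1: a reference experiment.** Let $P$ be the true experiment. Let $Q$ have the same parameters and covariates, but labels

$$y=\tfrac\alpha2\sqrt{1-\beta^2}\,\langle g,v\rangle+s\xi,$$

with fresh independent $\xi\sim N(0,1)$.

A player of the noisy game can simulate $Q$ during rounds $1,\dots,T-1$. Each message records the current state and all states $\pi_t$ reached in that round. This takes at most $(R+1)\lceil S\rceil\le S_1$ bits. Since $1-\alpha\le\epsilon$, Proposition 5 gives

$$Q[\|\hat\theta-\theta_*\|\le\epsilon]\le e^{-2m}.\tag{14}$$

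We compare $P$ and $Q$ by stopping the computation, as in Raz's truncated-path method [20]. Define

$$\Lambda_t=\frac{P(\pi_{\le t}\mid\Theta,w)}{Q(\pi_{\le t}\mid\Theta)},\qquad\mathcal A_t=\{\Lambda_j\le e^m\text{ for all }j\le t\}.$$

A referee stops the run when $\mathcal A_t$ first fails. Let $\mathcal H_t$ consist of the states and the referee's decisions up to batch $t$, with nothing recorded after a stop. On $\mathcal A_t$, the law of $(\Theta,w,\pi_{\le t})$ under $P$ is at most $e^m$ times its law under $Q$.

Write $(\bar X,X',y)$ for batch $t+1$. Under $P$, we have $y=\bar X\theta+s\xi$ with $\xi=X'w$. The vector $\xi$ is standard Gaussian and independent of $(\Theta,w,\mathcal H_t,\bar X)$.

**Step 2: $\xi$ is hidden.** We use the identity

$$(U-\beta I)(U-\beta I)^*=\beta(U-I)(U-I)^*+(1-\beta)^2I.$$

It lets us generate $\bar X$ as $X^0+\ell Z$, where $Z$ is an independent standard Gaussian matrix and $\ell^2=\kappa^{-1}+(1-\beta)\tau^2/4$. The rows of $X^0$ are fresh copies of

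$$\Big(\tfrac{\sqrt\beta}2(Ug+\tau z-g),\ \sqrt{1-\ell^2}\,x^{(2)}\Big).$$

In particular, round $T$ of the noisy game can simulate $X^0$.

Take $\mathcal S=(\mathcal H_t,X^0)$, and let $\theta'$ be a conditionally independent copy of $\theta$ given $\mathcal S$ under $P$. On $\mathcal A_t$, it is a randomized function of $(\pi_{\le t},X^0)$. Use the same function under $Q$, where $\omega$ is independent of $(U,v,\pi_{\le t},X^0)$. Proposition 5 for the first block of $\theta$ and the cap bound for the second give, for $\rho\le\epsilon$,

$$P[\mathcal A_t,\ \|\theta-\theta'\|\le\rho]\le e^me^{-2m}\min\{1,(\rho/\tau)^{p-1}\}.$$

Integrating, the left side of (9) is at most $2e^{-m}(\ell\tau)^{-B-2}$. This is at most $(2\pi)^{-B}$, because $m/B\ge N^2/2$ and $\ell\tau\ge N^{-421}$.

Given $\Theta$, the entries of $\bar X\theta$ are independent centered Gaussians of variance at most $1$. So Lemma 6 applies. Since $\xi$ is independent of $(\mathcal S,Z)$, which determines $(\mathcal H_t,\bar X)$, we get

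$$I_{\mathcal A_t}(\xi;y\mid\mathcal H_t,\bar X)\le I_{\mathcal A_t}(\xi;y\mid\mathcal S,Z)\le CBN^{-49}.\tag{15}$$

**Step 3: $w$ is hidden.** Let $\mathsf D_t=\mathsf D(w\mid\Theta,\mathcal H_t)$, so $\mathsf D_0=0$. Given $(\Theta,\mathcal H_t)$, the pair $(\bar X,y)$ is independent of $w$. Conditioning on it therefore leaves $\mathsf D_t$ unchanged.

Condition on $(\mathcal H_t,\bar X,y)$ within $\mathcal A_t$. Then $\xi=(y-\bar X\theta)/s$ is a function of $\Theta$, and $\pi_{t+1}$ is a function of $X'$. Given also $(\Theta,w)$, the matrix $X'$ is Gaussian conditioned on $X'w=\xi$. So Lemma 7 applies. The referee's next decision adds at most one bit. Averaging and using (15),

$$\mathsf D_{t+1}\le(1+2r/p)(\mathsf D_t+CBN^{-49})+S/r+Cr\ln(ep/r)+1.$$

Since $rR\le p$, for all $t\le R$ we have

$$\mathsf D_t\le CR\big(BN^{-49}+S/r+r\ln(ep/r)\big)\le CpN^{-46}.\tag{16}$$

**Step 4: the referee rarely stops.** The expected increment of the stopped log-likelihood ratio in batch $t+1$ equals

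$$I_{\mathcal A_t}(w;\pi_{t+1}\mid\Theta,\mathcal H_t)+\mathbb E_{\mathcal A_t}\mathrm{KL}\big(P(\pi_{t+1}\mid\Theta,\mathcal H_t)\,\big\|\,Q(\pi_{t+1}\mid\Theta,\pi_t)\big).$$

The first term is at most $\mathsf D_{t+1}$. By data processing, the second is at most the expected divergence between the laws of the whole batch. We split that divergence into two parts.

- *The pair $(\bar X,y)$.* Given the underlying Gaussians $g,z,x^{(2)}$, a label has variance $s^2$ in both experiments. Its two means differ by
$$\alpha\langle x^{(1)},\vartheta-\theta_0\rangle+\tfrac{\alpha\tau}2\langle z,\theta_0\rangle+\tau\langle x^{(2)},\omega\rangle.$$
By (2), this has second moment at most $C\tau^2$. The contribution is at most $CB\tau^2/s^2$.
- *The matrix $X'$ given $(\bar X,y)$.* Under $Q$ it is standard Gaussian. The contribution is at most $I(X';X'w\mid\Theta,\mathcal H_t)$, which by Lemma 8 is at most $\mathsf D_t+CB^2/p$.

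Let $\Lambda$ be the likelihood ratio at the stop, or after batch $R$ if there is none. Summing and using (16),

$$\mathbb E_P\ln\Lambda\le CR\big(pN^{-46}+B\tau^2/s^2+B^2/p\big)\le CpN^{-21}\le Cm/N.$$

Since $\mathbb E_P\Lambda^{-1}\le1$, the negative part of $\ln\Lambda$ has expectation at most $1$. Markov's inequality gives $P[\mathcal A_R^c]\le C/N$. Together with (14),

$$P[\|\hat\theta-\theta_*\|\le\epsilon]\le C/N+e^me^{-2m}\le\epsilon$$

for $C_1$ large enough. ∎
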